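# Biorthogonal polynomials on the unit circle and exact spin transport in the non-Abelian Ablowitz–Ladik magnet of large rank.

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a suitable gauge the Lax matrix of the non-Abelian Ablowitz–Ladik hierarchy describes a chain of Grassmannian spins. Simulations of its integrable discrete-time dynamics suggest that, for every Grassmannian, the equilibrium spin correlation converges to the Kardar–Parisi–Zhang (KPZ) scaling function. We compute this correlation exactly, at all times, in the limit of large matrices. The answer is given by scalar biorthogonal polynomials on the unit circle. At long times it has dynamical exponent $3/2$ and a universal scaling function of Painlevé II type, given by the Prähofer–Spohn formula with the Tracy–Widom factor removed. We prove that this function is not a rescaling of the KPZ function.

MSC classes: 37K10, 42C05, 46L54, 82C23.

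## 1. Introduction.

The Ablowitz–Ladik hierarchy [AL] is attached to the recursion
$$\Psi_{j+1}=\mathcal L_j(z)\Psi_j,\qquad \mathcal L_j(z)=\begin{pmatrix}z&x_{j+1}\\ zy_{j+1}&1\end{pmatrix}.$$
For scalar coefficients this is the recursion of biorthogonal polynomials on the unit circle [AvM]. Cafasso [Ca] showed that matrix biorthogonal polynomials lead in the same way to the non-Abelian hierarchy.

The recursion also describes a magnet. If $\Omega_{j+1}=\mathcal L_j(1)\Omega_j$, then $\Omega_{j+1}^{-1}\mathcal L_j(z)\Omega_j$ is a scalar multiple of
$$u+iS_j,\qquad u=i\,\frac{z+1}{z-1},\qquad S_j=\Omega_j^{-1}\begin{pmatrix}1&0\\0&-1\end{pmatrix}\Omega_j .$$
In the scalar focusing case this is Ishimori's integrable Heisenberg chain [Is]. Refactorizing products of such matrices gives an integrable time discretization. It was studied by Krajnik and Prosen [KP] and, for all Grassmannians, by Krajnik, Ilievski and Prosen [KIP].

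In equilibrium the spin of these deterministic systems is observed to spread over distances $t^{2/3}$. Kinetic arguments explain the exponent [GV, IDGVW]. Numerically the whole correlation profile agrees with the function $f_{\rm KPZ}$ that Prähofer and Spohn [PS] found for stochastic growth [LZP, DKSD, KP, T]. In [KIP] this agreement is proposed to hold for every Grassmannian, although higher cumulants are not those of KPZ [KSIP]. For recent theoretical approaches see [UVGD, KUD]. Rigorous correlation asymptotics are available for the Toda lattice on the ballistic scale [AN]. We know of no exact computation of the superdiffusive profile from a microscopic model.

*What is the scaling function of an integrable isotropic magnet?*

We answer this for the model of [KIP] when the size $n$ of the matrices tends to infinity. Let $\tau$ be the time step, $\chi$ the variance of one spin, and $V(\ell,t)$ the variance of the spin transferred across the segment from $(0,0)$ to $(\ell,t)$. We first express $V(\ell,t)$ exactly through the biorthogonal polynomials of the scalar weight
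$$(1+kz)^{-(t+\ell)/2}(1+k/z)^{-(t-\ell)/2},$$
where $k$ is an explicit function of $\tau$ and $\chi$ (Corollary 4.4). We then prove (Theorem 5.3)
$$V(\ell,t)\sim(\chi\tau t)^{2/3}\,g_\infty\!\left(\frac{\chi\ell}{2(\chi\tau t)^{2/3}}\right).$$
The spin correlation has the scaling function
$$f_\infty(\xi)=\tfrac14g_\infty''(\xi)=2\int_{\mathbb R}q(s)^2\,\partial_sP(s,\xi)\,ds,\qquad P(s,\xi)=a(s,\xi)\,a(s,-\xi).$$
Here $q$ is the Hastings–McLeod solution of Painlevé II, and $a$ is the Baik–Rains solution of its Lax pair. With $F$ the GUE Tracy–Widom distribution, the comparison with KPZ is as follows (Theorem 6.2).

| | $g(\xi)$ is the variance of the distribution function | order of $g(\xi)-2\xi$ as $\xi\to+\infty$ |
|---|---|---|
| KPZ | $\partial_s\big(F(s)\int_{-\infty}^sP(r,\xi)\,dr\big)$ | $\xi^{-8}e^{-8\xi^3/27}$ |
| magnet | $P(s,\xi)$ | $\xi^{-5}e^{-8\xi^3/27}$ |

Thus the limit is universal, but it is not the KPZ function.

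Throughout, $n\to\infty$ is taken before $t\to\infty$. We do not prove that these limits commute, and we do not determine the scaling function at fixed $n$.

The paper is arranged as follows.

- Section 2 defines the model and its large rank limit.
- Section 3 studies the scalar polynomials.
- Section 4 proves the exact formula.
- Section 5 takes the long time limit.
- Section 6 compares the result with KPZ.

## 2. The Grassmannian magnet and its large rank limit.

Write $\operatorname{tr}=\frac1n\operatorname{Tr}$. A *spin* is a Hermitian $n\times n$ matrix with $S^2=1$ and prescribed trace $\operatorname{tr}S=m_n$. Spins form a Grassmannian. We assume $m_n\to m\in(-1,1)$; the square blocks of [Ca] correspond to $m=0$. For $\tau>0$ put
$$\chi=1-m^2,\qquad R=\sqrt{\tau^2+\chi},\qquad k=\frac{R-\tau}{R+\tau},\qquad p=\frac k{1+k}.$$
The two-body map of [KIP], with their parameter equal to $-2\tau$, is
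$$\tilde S_1=(\Sigma-2i\tau)S_2(\Sigma-2i\tau)^{-1},\quad \tilde S_2=(\Sigma-2i\tau)S_1(\Sigma-2i\tau)^{-1},\quad \Sigma=S_1+S_2. \tag{2.1}$$
It conserves $\Sigma$, and comparing powers of $u$ gives the zero-curvature equation
$$(\tau+u+i\tilde S_1)(\tau-u+iS_1)=(\tau-u+i\tilde S_2)(\tau+u+iS_2). \tag{2.2}$$

Space-time has vertices $(\ell,t)$ with $t\ge0$ and $\ell+t$ even. Edges join $(\ell,t)$ to $(\ell\pm1,t+1)$, and each edge carries a spin. The spins between levels $0$ and $1$ are independent and uniform, which is the infinite temperature state. If the lower edges of a face carry $S_1,S_2$ from left to right, its upper edges carry $\tilde S_1,\tilde S_2$. A path is *spacelike* if $\ell$ increases at every step.

The *spin transfer* $J(\ell,t)$ vanishes at the origin and increases by $S-m_n$ along each edge traversed from left to right. It is well defined because $\Sigma$ is conserved.

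The same construction makes sense in a tracial $C^*$-algebra $(\mathcal A,\operatorname{tr})$, starting from freely independent self-adjoint involutions of trace $m$. We call this the *free model*. Recall that freeness means that an alternating product of traceless elements from different algebras is traceless.

**Proposition 2.1.** *The expected trace of any polynomial in the spins converges, as $n\to\infty$, to its trace in the free model. In the free model, the spins on any spacelike path are free.*

*Proof.* Since $\Sigma^2$ commutes with $S_1$ and $S_2$, we may replace $\Sigma-2i\tau$ in (2.1) by its unitary polar factor. So $(\tilde S_1,\tilde S_2)$ is unitarily conjugate to $(S_2,S_1)$. The map also commutes with unitary conjugation. Hence it preserves the product of uniform measures.

A finite spacelike path is part of one obtained from the initial zigzag by finitely many applications of (2.1). Its spins are therefore independent and uniform.

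Approximating $(\Sigma-2i\tau)^{-1}$ by polynomials, we see that every spin is a norm limit of polynomials in the initial spins, uniformly in $n$ and in $\mathcal A$. Both assertions now follow from the asymptotic freeness of independent unitarily invariant matrices [V1]. $\square$

We can therefore define
$$V(\ell,t)=\lim_{n\to\infty}\mathbb E\operatorname{tr}J(\ell,t)^2 .$$
By translation invariance and polarization, the correlation between the spins of two cells, each of two sites, is
$$C(\ell,t):=\lim_{n\to\infty}\mathbb E\operatorname{tr}\big[(J(\ell+2,t)-J(\ell,t))J(2,0)\big]=\frac{V(\ell+2,t)-2V(\ell,t)+V(\ell-2,t)}2. \tag{2.3}$$
For $|\ell|\ge t$ we have $V=\chi|\ell|$. From now on we work in the free model, with $|\ell|\le t$, and set
$$M=\frac{t+\ell}2,\qquad N=\frac{t-\ell}2 .$$

## 3. A scalar Toeplitz lattice and its Christoffel transformations.

Let
$$A_\infty(z)=(1+kz)^M,\qquad B_\infty(z)=(1+k/z)^N,\qquad \gamma=\frac1{A_\infty B_\infty},$$
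and let $[\,\cdot\,]_j$ denote Laurent coefficients on the unit circle. Define
$$A_d(z)=1+\dots+y_dz^d,\qquad B_d(z)=1+\dots+x_dz^{-d}$$
by the conditions
$$[\gamma A_d]_j=[\gamma B_d]_{-j}=0,\qquad 1\le j\le d. \tag{3.1}$$
Put $h_d=[\gamma A_d]_0=[\gamma B_d]_0$. In the notation of [Ca], $z^dB_d=p^{(1)}_d$ and $A_d=\tilde p^{(2)}_d$. The Szegő recursion is
$$A_d=A_{d-1}+y_dz^dB_{d-1},\qquad B_d=B_{d-1}+x_dz^{-d}A_{d-1},\qquad h_d=(1-x_dy_d)h_{d-1}. \tag{3.2}$$

**Proposition 3.1.** *For $0<k<1$ these polynomials exist and are unique. For $d\ge1$ we have $x_d,y_d\ge0$ and $x_dy_d<1$. For $d\ge\max(M,N)$ we have $A_d=A_\infty$, $B_d=B_\infty$ and $h_d=1$.*

*Proof.* The bi-infinite Toeplitz matrix of $\gamma(-z)$ is a product of totally nonnegative unitriangular matrices. By Cauchy–Binet its minors are nonnegative, and its principal $d\times d$ Toeplitz minors $\Delta_d$ are at least $1$. By Cramer's rule, $h_d=\Delta_{d+1}/\Delta_d$, while $x_d\Delta_d$ and $y_d\Delta_d$ are the two minors obtained by shifting the columns by one. The last statement follows from uniqueness in (3.1). $\square$

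In this section and the next, a prime marks objects with $M$ replaced by $M-1$. Thus $\gamma'=(1+kz)\gamma$.

**Proposition 3.2.** *For $d\ge0$, with $A'_{-1}=0$,*
$$B'_d+x_{d+1}z^{-d-1}A'_d=B_{d+1},\qquad B'_d-kx_{d+1}z^{-d}A'_d\in\mathbb C B_d, \tag{3.3}$$
$$A_d+ky'_dz^{d+1}B_d=(1+kz)A'_d,\qquad A_d-y'_dz^dB_d\in\mathbb C\,(1+kz)A'_{d-1}. \tag{3.4}$$

*Proof.* The two sides of the equality in (3.3) have the same extreme coefficients. After multiplication by $\gamma'$, both have zero coefficients in degrees $-d,\dots,-1$. Hence they agree. The second expression in (3.3) therefore equals $B_{d+1}-x_{d+1}(1+kz)z^{-d-1}A'_d$. So it satisfies the orthogonality conditions of $B_d$, and it has degree at most $d$ in $1/z$.

The equality in (3.4) follows in the same way, multiplying by $\gamma$. The last expression then equals $(1+kz)(A'_d-y'_dz^dB_d)$. The second factor has degree less than $d$, and its product with $\gamma'$ has zero coefficients in degrees $1,\dots,d-1$. $\square$

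Set $\hat A_d=A_d/A_\infty$, $\hat B_d=B_d/B_\infty$ and $P_d(z)=\hat A_d(z)\hat B_d(z)/h_d$. For $z>0$, Proposition 3.1 and (3.2) show that all three are positive and increase to $1$ with $d$.

**Definition 3.3.** Let $D$ be the integer random variable with
$$\mathbb P(D\le d)=P_d(1)=\frac{A_d(1)B_d(1)}{(1+k)^th_d},\qquad d\ge0.$$

For small complex $\alpha,\beta$ put
$$\psi_d(\alpha)=\begin{pmatrix}\psi_d^+\\ \psi_d^-\end{pmatrix}=\sqrt{\frac{\gamma(e^{2\alpha})}{h_d}}\begin{pmatrix}e^{d\alpha}B_d(e^{2\alpha})\\ e^{-d\alpha}A_d(e^{2\alpha})\end{pmatrix},\qquad \psi_{-1}=0,$$
$$K_d(\alpha,\beta)=\psi^+_d(\alpha)\psi^-_d(\beta)-e^{\alpha-\beta}\psi^+_{d-1}(\alpha)\psi^-_{d-1}(\beta),\qquad K=\sum_{d\ge0}K_d .$$
The sum is finite. Write $\nabla c_d=c_d-c_{d-1}$ with $c_{-1}=0$, and let
$$\phi(z)=(1+k)^{-\ell}\,\frac{A_\infty(z)}{B_\infty(z)},\qquad E(\alpha)=e^{pt\alpha}\phi(e^{2\alpha})^{-1/2}.$$
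Then $E(\alpha)=1+O(\alpha^2)$ and
$$K_d(\alpha,\beta)=\frac{E(\alpha)}{E(\beta)}\,e^{(d-pt)(\alpha-\beta)}\,\nabla\frac{\hat B_d(e^{2\alpha})\hat A_d(e^{2\beta})}{h_d}. \tag{3.5}$$

**Proposition 3.4.** *Each $K_d$ is symmetric, and $K_d(\alpha,\bar\beta)$ is a positive semidefinite kernel. Moreover $\sum_{j\le d}K_j(\alpha,\alpha)=P_d(e^{2\alpha})$, $\mathbb ED=pt$, and*
$$\partial_\alpha\partial_\beta\sum_{j\le d}K_j\Big|_{0}=\mathbb E\big[(D-pt)^2;\,D\le d\big]+\frac{4\,\partial_z\hat A_d(1)\,\partial_z\hat B_d(1)}{h_d}. \tag{3.6}$$
*In particular $\partial_\alpha\partial_\beta\log K|_0=\operatorname{Var}D$.*

*Proof.* For $d\ge1$ the recursion (3.2) reads
$$\psi_d=\frac1{\sqrt{1-x_dy_d}}\begin{pmatrix}1&x_d\\y_d&1\end{pmatrix}v_d,\qquad v_d=\begin{pmatrix}e^\alpha&0\\0&e^{-\alpha}\end{pmatrix}\psi_{d-1}. \tag{3.7}$$
Therefore
$$K_d(\alpha,\beta)=\frac1{1-x_dy_d}\,v_d(\alpha)^{\mathrm T}\begin{pmatrix}y_d&x_dy_d\\x_dy_d&x_d\end{pmatrix}v_d(\beta),$$
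and the matrix is positive semidefinite. The case $d=0$ is clear, and the diagonal sum telescopes.

Let a dot denote $z\partial_z$. By (3.2),
$$\nabla\frac{B_d\dot A_d-\dot B_dA_d}{h_d}=\frac d{h_d}\big(y_dz^dB_{d-1}B_d+x_dz^{-d}A_{d-1}A_d\big)=d\,\nabla\frac{A_dB_d}{h_d}.$$
Hence $W_d=(\hat B_d\partial_z\hat A_d-\hat A_d\partial_z\hat B_d)(1)/h_d$ satisfies $\nabla W_d=(d-pt)\nabla P_d(1)$. Since $W_d=0$ for large $d$, we get $\mathbb ED=pt$. Differentiating (3.5) gives
$$\partial_\alpha\partial_\beta K_d|_0=-(d-pt)^2\nabla P_d(1)+2(d-pt)\nabla W_d+4\nabla\frac{\partial_z\hat A_d(1)\,\partial_z\hat B_d(1)}{h_d},$$
which proves (3.6). Finally, $K$ is symmetric and $K(\alpha,\alpha)=1$, so its first derivatives vanish at the origin. $\square$

## 4. From the matrix Lax pair to the scalar polynomials.

Put
$$u_\pm=u\pm im,\qquad \zeta(u)=\frac{u_+-R}{u_++R},\qquad \eta(u)=\frac{u_--R}{u_-+R},\qquad z(u)=\zeta(u)\eta(u).$$
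Both $\zeta$ and $\eta$ map the right half-plane onto the unit disc. We normalize the Lax matrix by
$$L(S;u)=\frac{u+\tau+iS}{u_++R},\qquad L(S;u)^{-1}=\frac{(1+k)(u+\tau-iS)}{(u_-+R)(1+kz)}. \tag{4.1}$$
Both expressions are bounded and holomorphic for $\operatorname{Re}u>0$.

Attach $L(S;u)$ to each step up and to the right, and $L(S;-u)$ to each step up and to the left. Let $T(u)$ be the ordered product along an upward path from $(0,0)$ to $(\ell,t)$, with later factors on the left. By (2.2) it does not depend on the path, and
$$T(u)=1+\frac{iJ(\ell,t)+(\tau-R)\ell}{u}+O(u^{-2}). \tag{4.2}$$

Let $H_+$ and $H_-$ be the Hardy subspaces of $L^2(i\mathbb R)$ for the right and left half-planes, with projections $\pi_\pm$. For $d\ge0$ define
$$e_d=\frac{\zeta^dB_d(z)}{u_++R},\qquad f_d=\frac{\eta^{-d}A_d(z)}{u_--R},$$
and let $\mathcal E,\mathcal F$ be their closed spans. For $m=0$ this is, up to a common factor, the basis of [CMV] for the weight $\gamma(\zeta^2)$.

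We first fix $M,N$ and take $\tau$ large, so that $k$ is small. Replacing $A_d,B_d$ by $1$ gives orthogonal bases of $H_\pm$. The map sending these bases to $e_d,f_d$ is $B_\infty\pi_++A_\infty\pi_-$ plus a finite rank operator of norm $O(k)$. It is thus $1+O(k)$, and $L^2=\mathcal E\oplus\mathcal F$. Let $\Pi$ be the projection onto $\mathcal E$ along $\mathcal F$.

**Proposition 4.1.** *We have $\Pi\varphi=\sum_{j\ge0}\lambda_j(\varphi)e_j$, where*
$$\lambda_j(\varphi)=\frac{R}{\pi i\,h_j}\int_{i\infty}^{-i\infty}\frac{\zeta^{-j}A_j(z)\gamma(z)}{u_+-R}\,\varphi(u)\,du .$$

*Proof.* First,
$$\lambda_j(e_d)=\frac1{2\pi i\,h_j}\oint\gamma A_jB_d\,\zeta^{d-j}\frac{d\zeta}{\zeta}.$$
Expand $\gamma A_jB_d$ in powers $z^l$. Closing the contour in one half-plane or the other, the term $z^l$ contributes nothing if $l\ge0$ and $l>j-d$, or if $l\le0$ and $l<j-d$. For $j\ne d$ the remaining coefficients vanish by (3.1). For $j=d$ only $l=0$ remains, and it gives $1$.

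In $\lambda_j(f_d)$ the same argument leaves only the coefficients $[\gamma A_jA_d]_l$ with $\min(j,d)<l\le\max(j,d)$. These vanish by (3.1). $\square$

The next statement links the matrix problem to the scalar one.

**Proposition 4.2.** *Let $S^2=1$, $L=L(S;u)$ and $\Gamma=\dfrac{S-m}{i(R+\tau)}$. Then*
$$L\,(e'_d+x_{d+1}\Gamma f'_d)\in\mathcal E\otimes\mathbb C[S],\qquad L^{-1}(f_d+y'_d\,\Gamma e_d)\in\mathcal F'\otimes\mathbb C[S].$$

*Proof.* We have $\Gamma^2=-k+\frac{2im}{R+\tau}\Gamma$. For scalar functions $e,f$ this gives
$$(1+k)(u+\tau+iS)(e+\Gamma f)=(1-\Gamma)\big[(u_++R)e-k(u_--R)f\big]+(k+\Gamma)\big[(u_+-R)e+(u_-+R)f\big],$$
$$(1+k)(u+\tau-iS)(f-\Gamma e)=(1+\Gamma)\big[(u_-+R)f-k(u_+-R)e\big]+(k-\Gamma)\big[(u_--R)f+(u_++R)e\big].$$
In the first line take $e=e'_d$ and $f=x_{d+1}f'_d$. The square brackets become
$$\zeta^d\big(B'_d-kx_{d+1}z^{-d}A'_d\big),\qquad \zeta^{d+1}\big(B'_d+x_{d+1}z^{-d-1}A'_d\big).$$
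By (3.3), division by $u_++R$ makes them multiples of $e_d$ and $e_{d+1}$.

In the second line take $f=f_d$ and $e=-y'_de_d$. The square brackets become
$$\eta^{-d-1}\big(A_d+ky'_dz^{d+1}B_d\big),\qquad \eta^{-d}\big(A_d-y'_dz^dB_d\big).$$
By (3.4), division by $(u_-+R)(1+kz)$ makes them multiples of $f'_d$ and $f'_{d-1}$. Now use (4.1). $\square$

**Theorem 4.3.** *For every $\tau>0$ and all $M,N\ge0$,*
$$\operatorname{tr}\big[T(u)T(v)^{-1}\big]=\gamma(z(v))\sum_{d=0}^{\max(M,N)}\left(\frac{\zeta(u)}{\zeta(v)}\right)^d\nabla\frac{B_d(z(u))\,A_d(z(v))}{h_d}. \tag{4.3}$$

*Proof.* For fixed imaginary $u,v$, both sides are real analytic in $\tau>0$, by (2.1) and Proposition 3.1. So we may take $\tau$ large. Then $L=1+O(1/\tau)$ uniformly on the imaginary axis, and all Neumann series below converge in norm.

We work in $B(L^2(i\mathbb R))\otimes\mathcal A$, and tensor scalar subspaces with $L^2(\mathcal A)$ without changing notation. An operator is *centered* if its partial trace over $\mathcal A$ is zero. We shall prove
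$$\operatorname{tr}\big(T\pi_+T^{-1}\big)=\Pi. \tag{4.4}$$
The mechanism is that of operator-valued subordination [V2].

*Step 1. The space $TH_-$ is the graph of a centered operator $X:\mathcal F\to\mathcal E$. Its norm is $O(1/\tau)$, and it involves only the $M$ spins on the straight path from $(-N,N)$ to $(\ell,t)$.*

We use induction on $M$. For $M=0$ we have $TH_-=H_-=\mathcal F$, so $X=0$. For $M\ge1$ write $T=LT'$ with $L=L(S;u)$. By Proposition 2.1, $S$ is free from the spins in $X'$. Decompose
$$L=\begin{pmatrix}L_{11}&L_{12}\\L_{21}&L_{22}\end{pmatrix}:\ \mathcal F'\oplus\mathcal E'\longrightarrow\mathcal F\oplus\mathcal E .$$
The off-diagonal blocks are $O(1/\tau)$, and $L_{11}$ has bounded inverse. The image of the graph of $X'$ is the graph of
$$X=L_{21}L_{11}^{-1}+\big(L_{22}-L_{21}L_{11}^{-1}L_{12}\big)\,X'\big(1+L_{11}^{-1}L_{12}X'\big)^{-1}L_{11}^{-1}.$$
Proposition 4.2 says that
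$$L_{11}^{-1}L_{12}\,e'_d=-x_{d+1}\Gamma f'_d,\qquad L_{21}L_{11}^{-1}f_d=y'_d\,\Gamma e_d .$$
Since $\operatorname{tr}\Gamma=0$, both operators are centered.

Now expand the inverse in the formula for $X$. Each term is an alternating product of the centered operators $X'$ and $L_{11}^{-1}L_{12}$, beginning and ending with $X'$, and multiplied on each side by an operator depending only on $S$. Split these two outer factors into scalar and centered parts. Freeness shows that every resulting term is centered. Hence $X$ is centered.

*Step 2.* The substitution $u\mapsto-u$ exchanges $H_+$ with $H_-$, $\zeta$ with $1/\eta$, and $z$ with $1/z$. Together with $M\leftrightarrow N$, it exchanges $e_d$ with $-f_d$. So the same induction shows that $TH_+$ is the graph of a small centered operator $Y:\mathcal E\to\mathcal F$. It involves only the $N$ spins on the straight path from $(\ell,t)$ to $(M,M)$.

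The two straight paths form one spacelike path, so the spins in $X$ are free from those in $Y$. The operator $T\pi_+T^{-1}$ projects onto the graph of $Y$ along the graph of $X$. Relative to $\mathcal E\oplus\mathcal F$ it equals
$$\begin{pmatrix}1\\Y\end{pmatrix}(1-XY)^{-1}\begin{pmatrix}1&-X\end{pmatrix}.$$
Every nonempty alternating word in $X,Y$ is centered. This proves (4.4).

*Step 3.* For $\operatorname{Re}u>0$ we have $\pi_+\varphi(u)=\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{\varphi(v)}{u-v}\,dv$. Comparing kernels in (4.4), with the help of Proposition 4.1, gives
$$\frac{\operatorname{tr}[T(u)T(v)^{-1}]}{v-u}=\frac{2R\,\gamma(z(v))}{(u_++R)(v_+-R)}\sum_{d\ge0}\left(\frac{\zeta(u)}{\zeta(v)}\right)^d\frac{B_d(z(u))A_d(z(v))}{h_d}.$$
Since
$$\frac{2R(v-u)}{(u_++R)(v_+-R)}=1-\frac{\zeta(u)}{\zeta(v)},$$
summation by parts gives (4.3). $\square$

**Corollary 4.4 (exact spin transfer).** *For all $\tau>0$, $m\in(-1,1)$ and $|\ell|\le t$,*
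$$V(\ell,t)=4R^2\operatorname{Var}D .$$

*Proof.* Take the logarithm of (4.3) and compare the coefficients of $1/(uv)$. On the left, (4.2) gives $\operatorname{tr}J^2$. On the right we have $\zeta(u)=e^\alpha$ and $z(u)=e^{2\alpha}$ to first order, with $\alpha=-2R/u$, and likewise for $v$. Factors depending on only one variable do not contribute. So the coefficient is $4R^2\partial_\alpha\partial_\beta\log K|_0$, and Proposition 3.4 applies. $\square$

**Example 4.5.** For $M=N=1$ we have $h_0=(1-k^2)^{-1}$. Thus $D$ is a Bernoulli variable with $\mathbb P(D=0)=\frac{1-k}{1+k}$, and $V(0,2)=2\chi(1-k)$.

## 5. Long time asymptotics and Painlevé II.

We recall the special functions involved. The Hastings–McLeod solution [HM] of $q''=sq+2q^3$ is positive. It satisfies $q=\operatorname{Ai}(s)(1+O(e^{-s^{3/2}}))$ at $+\infty$ and $q\sim\sqrt{-s/2}$ at $-\infty$. If $\mathsf A_s$ is the operator on $L^2(s,\infty)$ with kernel $\int_0^\infty\operatorname{Ai}(r+l)\operatorname{Ai}(r'+l)\,dl$, then [TW]
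$$F(s)=\det(1-\mathsf A_s)=\exp\Big(-\int_s^\infty(r-s)q(r)^2dr\Big).$$
Define
$$a(s,w)=1-\int_s^\infty\big[(1-\mathsf A_s)^{-1}\!\operatorname{Ai}\big](r)\Big(e^{w^3/3-wr}-\int_0^\infty\operatorname{Ai}(r+l)e^{wl}dl\Big)dr \tag{5.1}$$
and $b(s,w)=e^{w^3/3-sw}a(s,-w)$. These are the Baik–Rains functions, with the opposite sign for $b$. They satisfy [BR, Ba]
$$\partial_sa=qb,\qquad \partial_sb=qa-wb, \tag{5.2}$$
$$\partial_wa=q^2a-(q'+wq)b,\qquad \partial_wb=(q'-wq)a+(w^2-s-q^2)b. \tag{5.3}$$

In this section $m$ is fixed, and limits are taken along any sequence such that
$$\tau\text{ is bounded},\qquad \tau t\to\infty,\qquad \frac{\chi\ell}{2(\chi\tau t)^{2/3}}\to\xi\in\mathbb R. \tag{5.4}$$
The time step $\tau$ may tend to zero. Put $\sigma=(\chi\tau t)^{1/3}/(2R)$.

**Proposition 5.1.** *Let $d=pt+\sigma s$ and $z=e^{w/\sigma}$. Locally uniformly in $s\in\mathbb R$ and $w\in\mathbb C$,*
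$$\hat A_d(z)\to a(s+\xi^2,-\xi-w),\qquad \hat B_d(z)\to a(s+\xi^2,\xi+w),\qquad h_d\to1.$$
*For every $\kappa>0$ these three quantities are $1+O(e^{-\kappa s})$, uniformly for $s$ bounded below and $w$ bounded.*

*Proof.* We use the Marchenko equations of Geronimo and Case [GC]. Let $\phi_j=[\phi]_j$ and $\tilde\phi_j=[1/\phi]_{-j}$. Since $1-2p=\tau/R$ and $p(1-p)=\chi/(4R^2)$, Taylor expansion gives
$$\log\phi(e^{w/\sigma})=pt\,w/\sigma+\xi w^2+w^3/3+o(1). \tag{5.5}$$
This is uniform as $\tau\to0$, because the odd Taylor coefficients of $\log(1+ke^\omega)$ beyond the first vanish at $k=1$.

On the circle $z=e^{\kappa/\sigma+i\vartheta}$ put $\rho=|z+k|^2$ and $\varepsilon=(1-k^2)(|z|^2-1)$. Then $|1+kz|^2=\rho-\varepsilon$, so
$$\frac d{d\rho}\log|\phi|^2=\frac{\ell\rho+N\varepsilon}{\rho(\rho-\varepsilon)}.$$
Here $N\varepsilon\ge c\kappa\sigma^2$ and $\ell=O(\sigma^2)$. For large fixed $\kappa$ it follows that $|\phi(z)|\le\phi(|z|)e^{-\sigma^2\vartheta^2}$ for $|\vartheta|\le\pi$.

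Write $j=pt+\sigma(r-\xi^2)$. Cauchy's formula on this circle and dominated convergence give the statements about $\phi_j$ in
$$\sigma\phi_j\to e^{r\xi-\xi^3/3}\operatorname{Ai}(r),\qquad \sigma\tilde\phi_j\to e^{-r\xi+\xi^3/3}\operatorname{Ai}(r),\qquad \sigma|\phi_j|+\sigma|\tilde\phi_j|\le C_\kappa e^{-\kappa r}. \tag{5.6}$$
Those about $\tilde\phi_j$ follow by exchanging $M$ and $N$.

By (3.1), $\gamma A_d$ has no terms of degrees $1,\dots,d$. Multiplying by $B_\infty$ gives $\hat A_d=U+\phi^{-1}W$, where $U$ contains only degrees $\le0$ and $W$ only degrees $>d$. On the other hand, $\hat A_d-1$ contains only positive degrees, and $\phi\hat A_d$ only degrees $\le d$. Eliminating $U$ from these two conditions, we obtain on $\ell^2(j>d)$
$$(1-\mathsf K)W=-(\phi_j)_{j>d},\qquad \mathsf K_{ij}=\sum_{l\ge0}\phi_{i+l}\tilde\phi_{j+l},$$
together with
$$\hat A_d(z)=1+\sum_{j>d}W_j\Big(\frac{z^j}{\phi(z)}-\sum_{l\ge0}\tilde\phi_{j+l}z^{-l}\Big),\qquad h_d=1-\sum_{j>d}W_j\tilde\phi_j .$$

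Identify sequences with step functions of $r$. By (5.6), $\mathsf K$ converges in Hilbert–Schmidt norm to $e^{\xi r}\mathsf A_{s+\xi^2}e^{-\xi r}$. The Fredholm determinant of the limit is $F(s+\xi^2)>0$. Hence $(1-\mathsf K)^{-1}$ converges. It is uniformly bounded for $s$ bounded below, since $\mathsf K$ is small for large $s$.

The equation for $W$ now gives $\sigma|W_j|\le C_\kappa e^{-\kappa r}$. This proves the stated bounds and $h_d\to1$. Passing to the limit in the Riemann sums gives (5.1), evaluated at $(s+\xi^2,-\xi-w)$. The assertions for $\hat B_d$ follow from $z\mapsto1/z$, $M\leftrightarrow N$. $\square$

In particular $0\le a\le1$ and $b\ge0$ for real arguments. By (5.2), $\partial_s(a+b)\ge(q-|w|)(a+b)$. So $a$ and $b$ decay faster than any exponential as $s\to-\infty$, and by (5.3) so do their $w$-derivatives. Thus
$$P(s,\xi)=a(s,\xi)\,a(s,-\xi)$$
is a distribution function in $s$ with finite moments. We set
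$$g_\infty(\xi)=\int_{\mathbb R}(s-\xi^2)^2\,\partial_sP(s,\xi)\,ds,\qquad f_\infty=\tfrac14g_\infty''. \tag{5.7}$$

Proposition 5.1 gives convergence in law of $(D-pt)/\sigma$. To obtain the variance we must also control the lower tail.

**Proposition 5.2.** *In the regime (5.4), $K(\alpha,\bar\alpha)$ is uniformly bounded for $|\alpha|\le1/\sigma$.*

*Proof.* Suppose first that $M=N$, so that $x_d=y_d$. The first matrix in (3.7), with its scalar factor, then preserves $|\psi^+|^2-|\psi^-|^2$. This quantity vanishes at $d=0$, and its increment from $d$ to $d+1$ is
$$(e^{2\operatorname{Re}\alpha}-1)|\psi^+_d|^2+(1-e^{-2\operatorname{Re}\alpha})|\psi^-_d|^2 .$$
Let $d_0=\lfloor pt\rfloor$ and $|\alpha|=2/\sigma$. By (5.5), $E^{\pm1}$ is bounded. Proposition 5.1 then bounds $\psi_{d_0}$, and hence
$$|\operatorname{Re}\alpha|\sum_{d<d_0}|\psi_d(\alpha)|^2\le C.$$
The sum $\sum_{d>d_0}K_d(\alpha,\bar\alpha)$ is bounded, by (3.5), summation by parts and Proposition 5.1. From the definition of $K_d$ we conclude that
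$$K(\alpha,\bar\alpha)\le C+C|\alpha|\sum_{d<d_0}|\psi_d(\alpha)|^2\le \frac{C|\alpha|}{|\operatorname{Re}\alpha|}.$$
The logarithm of the last expression is integrable on the circle. Also $\log K(\alpha,\bar\alpha)$ is subharmonic, being the logarithm of a sum of squared moduli of holomorphic functions. The Poisson inequality proves the claim for $M=N$.

For general $M,N$ we return to the spins. The kernel $K$ depends only on $k,M,N$, so we may assume $m=0$, after replacing $\tau$ by $\tau/\sqrt\chi$. Put $\zeta=e^\alpha$ and $\hat T=\sqrt{\gamma(\zeta^2)/\gamma(1)}\;T$. Each factor of $\hat T$ has the form $\cos\theta+iS\sin\theta$, where $\theta=O(|\alpha|)$ is analytic in $\alpha$ and real for real $\alpha$. Thus $\hat T(\bar\alpha)^{-1}=\hat T(\alpha)^*$, and Theorem 4.3 gives
$$K(\alpha,\bar\alpha)=\operatorname{tr}\hat T(\alpha)\hat T(\alpha)^* .$$

Write $\hat T=Z\hat T_0$, where $\hat T_0$ belongs to the vertex $(0,2\lfloor t/2\rfloor)$ and $Z$ is a product along a spacelike path of $|\ell|=O(\sigma^2)$ edges. By the case $M=N$, it suffices to bound $\|Z\|$.

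Haagerup's inequality [Ha] bounds the norm of a combination of reduced words of length $l$ in a free group by $l+1$ times its $\ell^2$ norm. It applies to free traceless involutions $S_j$ as well: adjoin another one, $S_0$, use the free generators $S_0S_j$, and multiply words of odd length by $S_0$. Expanding $Z$, we find
$$\|Z\|\le e^{C|\ell|/\sigma^2}\sum_{l\ge0}(l+1)\binom{|\ell|}{l}^{1/2}(C/\sigma)^l\le C'.\qquad\square$$

**Theorem 5.3 (scaling limit).** *In the regime (5.4),*
$$(\chi\tau t)^{-2/3}\,V(\ell,t)\longrightarrow g_\infty(\xi).$$
*Consequently, for every $\varphi\in C^2_c(\mathbb R)$,*
$$\frac1{2\chi}\sum_{\ell\equiv t\ (2)}C(\ell,t)\,\varphi\!\left(\frac{\chi\ell}{2(\chi\tau t)^{2/3}}\right)\longrightarrow\int f_\infty(\xi)\varphi(\xi)\,d\xi .$$

*Proof.* We have $4R^2\sigma^2=(\chi\tau t)^{2/3}$. By Proposition 5.1, $(D-pt)/\sigma$ converges in law to the distribution $P(\,\cdot+\xi^2,\xi)$, with uniform exponential bounds on the upper tail. By Corollary 4.4 it remains to show that the lower tail contributes negligibly to the second moment.

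Let $d=\lfloor pt+\sigma s\rfloor$ and
$$\Phi(w,w')=\sum_{j\le d}K_j(w/\sigma,w'/\sigma).$$
By Propositions 3.4 and 5.2 and Cauchy–Schwarz, $\Phi$ is bounded on the unit bidisc, uniformly in $s$ and along the sequence. For real $w,w'$,
$$|\Phi(w,w')|^2\le P_d(e^{2w/\sigma})\,P_d(e^{2w'/\sigma}).$$
The right side tends to zero when we first take the limit (5.4) and then let $s\to-\infty$. By Vitali's theorem, so does $\partial_w\partial_{w'}\Phi(0,0)$.

Now divide (3.6) by $\sigma^2$. Its last term converges to $-4\,\partial_wa(s+\xi^2,-\xi)\,\partial_wa(s+\xi^2,\xi)$, which tends to zero as $s\to-\infty$. Therefore
$$\lim_{s\to-\infty}\limsup\ \sigma^{-2}\,\mathbb E\big[(D-pt)^2;\,D\le pt+\sigma s\big]=0 .$$
This proves the first assertion. It holds along every sequence (5.4), so the convergence is locally uniform in $\xi$. The second assertion follows from (2.3) by two summations by parts. $\square$

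## 6. Comparison with the KPZ scaling function.

Prähofer and Spohn [PS] showed that $f_{\rm KPZ}=\frac14g_{\rm KPZ}''$, where
$$g_{\rm KPZ}(\xi)=\int_{\mathbb R}(s-\xi^2)^2\,\partial_s^2\Big(F(s)\int_{-\infty}^sP(r,\xi)\,dr\Big)ds .$$
Replacing $F$ by $1$ gives exactly (5.7).

**Proposition 6.1.** *For all real $\xi$,*
$$f_\infty(\xi)=2\int q^2\,\partial_sP\,ds>0,\qquad g_\infty(\xi)-g_{\rm KPZ}(\xi)=2\int Q\,\partial_sP\,ds>0, \tag{6.1}$$
*where $Q(s)=\int_s^\infty(r-s)(1-F(r))\,dr$.*

*Proof.* The second identity follows from integration by parts and Fubini's theorem. For the first, put $\omega=e^{s\xi-\xi^3/3}$ and $\rho_\pm=\omega(a^2\pm b^2)$, with $a,b$ evaluated at $(s,\xi)$. Then $P=\omega ab$, and (5.2) and (5.3) give
$$\partial_sP=q\rho_+,\qquad \partial_s\rho_+=\xi\rho_-+4qP,\qquad \partial_s\rho_-=\xi\rho_+,$$
$$\partial_\xi P=\partial_s(q\rho_-)-2\xi\,\partial_sP,\qquad \partial_\xi\rho_-=(s-\xi^2+2q^2)\rho_+-4q'P .$$
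Differentiating (5.7) and integrating by parts, we get $g_\infty'=2\int q\rho_-\,ds$. Differentiating again, and using Painlevé II and $(\partial_s^2-\xi^2)\rho_+=4\partial_s(qP)$, we get
$$g_\infty''=2\int\big[(q''-\xi^2q)\rho_+-4qq'P\big]ds=8\int\big[q\,\partial_s(qP)-qq'P\big]ds=8\int q^2\,\partial_sP\,ds.\qquad\square$$

**Theorem 6.2.** *Let $\nu=2\xi/3$. As $\xi\to+\infty$,*
$$g_\infty(\xi)-2\xi\sim\frac{e^{-\nu^3}}{\sqrt3\,\pi\nu^5},\qquad g_{\rm KPZ}(\xi)-2\xi\sim\frac{4e^{-\nu^3}}{\sqrt3\,\pi\nu^8}.$$
*The function $f_\infty$ is an even probability density, and there is no $\lambda>0$ such that $f_\infty(\xi)=\lambda f_{\rm KPZ}(\lambda\xi)$ for all $\xi$.*

*Proof.* Write $\lesssim$ for an inequality up to a polynomial factor in $|s|$ and $\xi$. By (5.2),
$$b(s,\xi)=\int_{-\infty}^sq(r)a(r,\xi)e^{-\xi(s-r)}dr,\qquad 1-a(s,\xi)=\int_s^\infty qb\,dr .$$
The function $\xi r-\frac23r_+^{3/2}$ increases for $r\le\xi^2$. Hence $b\lesssim e^{-\frac23s_+^{3/2}}$ for $s\le\xi^2$. Also $b\le1/\omega$ for all $s$. It follows that $b$ and $1-a$ are $O(e^{-c\xi^3})$ on $s\ge\xi^2/16$, and on this half-line
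$$\partial_sP=\omega\operatorname{Ai}(s)\big(1+O(e^{-c\xi^3})\big).$$
On the complementary half-line, $\partial_sP\lesssim\omega e^{-\frac23s_+^{3/2}}$. Differentiating $\int e^{s\xi}\operatorname{Ai}(s)\,ds=e^{\xi^3/3}$ gives $\int(s-\xi^2)^2\omega\operatorname{Ai}\,ds=2\xi$. Therefore $g_\infty(\xi)-2\xi\to0$.

On $s\ge\xi^2/16$ we may likewise replace $q^2$ by $\operatorname{Ai}^2$, and $Q$ by the fourth primitive of $\operatorname{Ai}^2$ that vanishes at $+\infty$. The relative errors are $O(e^{-c\xi^3})$.

The integrands in (6.1), and their Airy replacements, are $\lesssim\exp(s\xi-2s_+^{3/2}-\xi^3/3)$. This exponent has its maximum $-\nu^3$ at $s=\xi^2/9$. On $s\le\xi^2/16$ it is smaller by at least $(\frac1{27}-\frac1{32})\xi^3$. So we can make the replacements on the whole line, with total error $O(e^{-\nu^3-c\xi^3})$. We write $\approx$ for equality up to such an error.

Insert
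$$\operatorname{Ai}(s)=\frac1{2\pi i}\int_{\operatorname{Re}w=\xi/3}e^{w^3/3-sw}dw$$
for each of the three Airy factors. By Fourier inversion, integration over $s$ imposes $w_1+w_2+w_3=\xi$. With $\nu_j=\xi-w_j$, the exponent becomes $-\nu_1\nu_2\nu_3$. Define
$$\langle\varphi\rangle=\frac1{4\pi^2}\iint\varphi\;e^{-\nu_1\nu_2\nu_3}\,dt_1dt_2,\qquad \nu_j=\nu+it_j,\quad t_1+t_2+t_3=0 .$$
We obtain
$$g_\infty''\approx8\langle1\rangle,\qquad g_\infty-g_{\rm KPZ}\approx2\langle\nu_1^{-4}\rangle .$$

When $\xi$ varies slightly, the contours of $\nu_1,\nu_2$ can be kept fixed. Hence $\partial_\xi^2\langle\nu_1^{-2}\nu_2^{-2}\rangle=4\langle1\rangle$. Since $g_\infty-2\xi\to0$, integrating twice from $+\infty$ and using the symmetry in the $\nu_j$ gives
$$g_\infty-2\xi\approx2\langle\nu_1^{-2}\nu_2^{-2}\rangle,\qquad g_{\rm KPZ}-2\xi\approx-\big\langle(\nu_1^{-2}-\nu_2^{-2})^2\big\rangle .$$

Finally,
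$$\nu_1\nu_2\nu_3=\nu^3+\tfrac\nu2(t_1^2+t_2^2+t_3^2)-it_1t_2t_3 .$$
Rescale $t_j$ by $\nu^{-1/2}$ and apply dominated convergence. This gives
$$\langle1\rangle\sim\frac{e^{-\nu^3}}{2\sqrt3\,\pi\nu},\qquad \langle\nu_1^{-2}\nu_2^{-2}\rangle\sim\frac{\langle1\rangle}{\nu^4},\qquad -\big\langle(\nu_1^{-2}-\nu_2^{-2})^2\big\rangle\sim\frac{4\langle(t_1-t_2)^2\rangle}{\nu^6}\sim\frac{8\langle1\rangle}{\nu^7},$$
and both asymptotic formulas follow.

The function $g_\infty$ is even, convex and asymptotic to $2|\xi|$. So $f_\infty$ is an even probability density. Suppose that $f_\infty(\xi)=\lambda f_{\rm KPZ}(\lambda\xi)$. Integrating twice from $+\infty$ gives $g_\infty(\xi)=\lambda^{-1}g_{\rm KPZ}(\lambda\xi)$. The common exponential rate forces $\lambda=1$, which contradicts (6.1). $\square$

**Remark 6.3.** A rough quadrature, which plays no role in the proofs, gives about $1.24$ for $g_\infty(0)$, against $1.15$ for $g_{\rm KPZ}(0)$. The scale-invariant product $f(0)g(0)$ is close to $0.62$ in both cases. A simulation with a fitted width would therefore have difficulty separating the two functions.

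**Remark 6.4.** Theorems 5.3 and 6.2 imply that the rescaled variances at finite $n$ cannot converge to rescalings of $g_{\rm KPZ}$ uniformly in $n$. It remains open whether they converge to such a rescaling for some fixed $n$, in particular for $n=2$.
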